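\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\<{\langle}
\def\>{\rangle}
\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\G{\Gamma}
\def\F{\mathrm F}
\def\FP{\mathrm{FP}}
\def\SL{\mathrm{SL}}
\def\OO{\mathcal O}
\def\LL{\mathcal L}
\def\e{\varepsilon}
\def\nrd{\operatorname{Nrd}}

\begin{document}

\title[Profinite completions and finiteness properties]
{The Schur multiplier, profinite completions and higher finiteness properties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a group is of type $\F_{n+1}$ if and only if it is the quotient
of a residually finite group with a finite classifying space by a normal
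subgroup of type $\F_n$. Consequently, Bridson's criterion for a normal
subgroup to have the same profinite completion as the ambient group remains
sharp for residually finite extensions with kernel of type $\F_n$, for every $n$.

We also construct a single residually finite group $\G$ with a finite
classifying space for which no algorithm can decide, given a subgroup $P$
together with a finite classifying space for $P$, whether
$\hat P\to\hat\G$ is an isomorphism, or whether $\hat P\cong\hat\G$.
\end{abstract}

\maketitle

\section*{Introduction}

Call a proper inclusion $u:P\hookrightarrow\G$ of finitely generated,
residually finite groups a \emph{Grothendieck pair} if it induces an
isomorphism $\hat u:\hat P\to\hat\G$ of profinite completions. Grothendieck
\cite{groth} asked whether there are such pairs with both groups finitely
presented. Platonov and Tavgen \cite{PT} found finitely generated examples,
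and Bridson and Grunewald \cite{BG} found finitely presented ones. Both
constructions begin with a short exact sequence
\begin{equation}\label{e:ses}
1\to N\overset{\iota}\to G\overset{\pi}\to Q\to 1
\end{equation}
and pass to its \emph{fibre product}
$\{(g,g')\mid\pi(g)=\pi(g')\}\le G\times G$. The underlying principle is the
following; see \cite[\S5]{BG}.

\begin{lemma}\label{l:BG}
If $N$ and $G$ are finitely generated, $\hat Q=1$ and $H_2(Q;\Z)=0$, then
$\hat\iota:\hat N\to\hat G$ is an isomorphism.
\end{lemma}

Bridson \cite[Theorem A]{B} proved that, for finitely presented $Q$, both
conditions on $Q$ are necessary, even if one considers only sequences with $G$
finitely presented and residually finite and $N$ finitely generated. (Finite
generation of $N$ is not mentioned in the statement of that theorem, but it is
needed for sufficiency, as one sees by taking $G$ free.) His sequences come
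from Wise's version \cite{wise} of the Rips construction \cite{rips}. That
method stops at finite generation: $G$ is 2-dimensional, and a finitely
presented normal subgroup of infinite index in such a group is free
\cite{bieri}.

Our first aim is to remove this limitation. Recall that a group is of
\emph{type $\F_n$} if it has a classifying space with finite $n$-skeleton, and
of \emph{type $\F$} if it has a finite classifying space. Every group is of
type $\F_0$, while $\F_1$ and $\F_2$ mean finitely generated and finitely
presented.

\begin{thmA}\label{t:main}
Let $Q$ be a finitely presented group and let $n\ge1$. There are sequences
\eqref{e:ses} in which $G$ is finitely presented and residually finite and $N$
is of type $\F_n$. The map $\hat\iota$ is an isomorphism for all such
sequences if and only if
\begin{enumerate}
\item $\hat Q=1$, and
\item $H_2(Q;\Z)=0$.
\end{enumerate}
If $Q$ is of type $\F_{n+1}$, both assertions remain true when $G$ is also
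required to be of type $\F$.
\end{thmA}

Taking $Q$ to be Higman's four-generator group, which is of type $\F$ and
satisfies (1) and (2), we obtain Grothendieck pairs $N\hookrightarrow G$ with
$N$ normal and of type $\F_n$. We know of no earlier pair in which the subgroup
is both normal and finitely presented. The new ingredient is a Rips
construction in every degree.

\begin{thmA}\label{t:rips}
Let $n\ge0$. A group $Q$ is of type $\F_{n+1}$ if and only if there is a
sequence \eqref{e:ses} in which $N$ is of type $\F_n$ and $G$ is residually
finite and of type $\F$.
\end{thmA}

The proof makes no use of small cancellation. To deduce Theorem \ref{t:main}
when $Q$ is not of type $\F_{n+1}$, and only for that purpose, we quote an
embedding theorem from the recent preprint \cite{OAI}.

\smallskip

Bridson \cite[Theorem B]{B} also showed that one cannot decide whether a
finitely presentable subgroup, given by generators, has the same profinite
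completion as a given finitely presented, residually finite overgroup. Having
proved that profinite triviality is undecidable \cite{BW1}, Bridson and Wilton
\cite{BW2} showed that the problem stays undecidable when a presentation of the
subgroup is supplied. In both theorems the ambient group varies and the
subgroups are fibre products. By a different method, we can fix the ambient
group and supply a finite classifying space for the subgroup. Let $\Sigma$ be
the set of primes congruent to $\pm3$ modulo $10$.

\begin{thmA}\label{t:decide}
For every recursively enumerable set $S\subset\Sigma$ there are a finite
complex $X$ and elements $b,x\in\pi_1X$ with the following properties. For
$n\ge1$, let $X_n$ be obtained from $X$ by attaching a $2$-cell along $bx^n$,
and put $P_n=\pi_1X_n$ and $\G=P_1$. Then:
\begin{enumerate}
\item each $X_n$ is aspherical and each $P_n$ is residually finite;
\item there is a recursive sequence of monomorphisms $u_n:P_n\to\G$, and $u_n$
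is not onto if $n>1$;
\item for $\ell\in\Sigma$, the map $\hat u_\ell$ is onto, and
$$
\hat u_\ell\text{ is an isomorphism}\iff \hat P_\ell\cong\hat\G
\iff \ell\notin S.
$$
\end{enumerate}
\end{thmA}

\begin{corA}\label{c:decide}
If $S$ is not recursive, then no algorithm can determine for which $n$ the map
$\hat u_n$ is an isomorphism, or for which $n$ one has $\hat P_n\cong\hat\G$.
Moreover, $\G$ has infinitely many pairwise non-isomorphic subgroups $P$ of
type $\F$ such that $P\hookrightarrow\G$ is a Grothendieck pair.
\end{corA}

These appear to be the first Grothendieck pairs of groups of type $\F$. The
analogue of the last assertion for finitely presented groups is due to Bridson
\cite{Bgenus}. One natural question is left open: we do not know whether $N$
can be taken to be of type $\F$ in Theorem \ref{t:rips} when $Q$ is of type
$\F$.

\section{The proof of Theorem \ref{t:rips}}

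We use the following facts without comment; see \cite[Chapters 7 and 8]{geo}.
Types $\F_n$ and $\F$ pass to extensions, and to finite graphs of groups whose
vertex and edge groups are of that type. For $n\ge2$, type $\F_n$ is equivalent
to finite presentability together with type $\FP_n$. If in \eqref{e:ses} $N$ is
of type $\F_n$ and $G$ is of type $\F_{n+1}$, then $Q$ is of type $\F_{n+1}$;
this gives one implication of Theorem \ref{t:rips}. We also need the classical
theorems of Gruenberg and Malcev that free products and semidirect products of
finitely generated, residually finite groups are residually finite.

By a \emph{product module} over a group $G$ we mean a direct product $M$ of
free right $\Z G$-modules. It is also a product module over every subgroup. If
$L$ is a finitely generated normal subgroup, then the coinvariants $M_L$ can be
formed factor by factor, so $M_L$ is a product module over $G/L$. The criterion
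of Bieri and Eckmann \cite[\S\S1--2]{bieri} reads as follows.

\begin{lemma}\label{l:BE}
Let $n\ge1$. A finitely generated group $G$ is of type $\FP_n$ if and only if
$H_j(G;M)=0$ for $0<j<n$ and all product modules $M$.
\end{lemma}

The next result is elementary for $n=0$ \cite[Lemma 2.1]{BG}, is the 1-2-3
Theorem of \cite{BBMS} for $n=1$, and is due to Cohen and Shusterman \cite{CS}
in general. We include a proof for $n\ge2$, since it is short.

\begin{prop}\label{p:fibre}
If in \eqref{e:ses} the groups $N$, $G$, $Q$ are of types $\F_n$, $\F_{n+1}$,
$\F_{n+2}$ respectively, then the fibre product $P$ is of type $\F_{n+1}$.
\end{prop}

\begin{proof}
Let $n\ge2$, $N_1=N\times1$ and $N_2=1\times N$. As $P/N_i\cong G$, the group
$P$ is of type $\F_n$, and we must show that $H_n(P;M)=0$ for each product
module $M$. Regard $\bar M=M_{N_1}$ as a product module over $G=P/N_1$. In the
Hochschild--Serre spectral sequence of \eqref{e:ses} with coefficients in
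$\bar M$, the rows $0<j<n$ vanish, as do $H_{n+1}(Q;\bar M_N)$ and
$H_n(G;\bar M)$. Hence $H_n(N_2;\bar M)_P=E^2_{0,n}=0$.

Generators $a_1,\dots,a_m$ of $N_1$ give an exact sequence
$M^m\to M\to\bar M\to0$, the first map being $(m_i)\mapsto\sum m_i(a_i-1)$.
This is a product of exact sequences of free $\Z N_2$-modules, so it is split
over $N_2$ and stays exact when $H_n(N_2;-)$ is applied. Thus
$H_n(N_2;M)_{N_1}=H_n(N_2;\bar M)$, and so $H_n(N_2;M)_P=0$. This is the term
$E^2_{0,n}$ in the spectral sequence of $1\to N_2\to P\to G\to1$ with
coefficients in $M$. The other terms of total degree $n$ vanish by Lemma
\ref{l:BE}.
\end{proof}

\noindent\textbf{The construction.}
We prove Theorem \ref{t:rips} by induction on $n$, for all $Q$ at once. For
$n=0$ take $G$ free. Assume the theorem for $n$, and let $Q$ be of type
$\F_{n+2}$. Choose a sequence \eqref{e:ses} with $N$ of type $\F_n$ and $G$
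residually finite of type $\F$. Its fibre product $P$ is of type $\F_{n+1}$, so
we may apply the inductive hypothesis a second time, to $P$. This gives
$$
1\to L\to\Theta\xrightarrow{(u,v)}P\to1
$$
with $L$ of type $\F_n$ and $\Theta$ residually finite of type $\F$. Here
$u,v:\Theta\to G$ are epimorphisms with $\pi u=\pi v$. Define
$$
G^+=\<\,G\times\Theta,\ t\mid
t^{-1}(u(\theta),\theta)\,t=(v(\theta),\theta)\ \text{ for }\theta\in\Theta\,\>.
$$
When $n=0$ this is in essence one of Miller's free-by-free groups
\cite{miller}.

Being an HNN extension of $G\times\Theta$ over $\Theta$, the group $G^+$ is of
type $\F$. Write $\bar\theta=(u(\theta),\theta)$. The relations can be put in
the form
$$
\bar\theta g\bar\theta^{-1}=u(\theta)\,g\,u(\theta)^{-1}\quad(g\in G),\qquad
\bar\theta t\bar\theta^{-1}=t\,v(\theta)u(\theta)^{-1},
$$
and the right-hand sides define an action of $\Theta$ on $G*\<t\>$. So
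$G^+=(G*\<t\>)\rtimes\Theta$, which is residually finite.

Since $\pi u=\pi v$, there is an epimorphism $G^+\to Q$ with
$(g,\theta)\mapsto\pi(g)$ and $t\mapsto1$. Let $N^+$ be its kernel. The
following proposition completes the induction.

\begin{prop}
$N^+$ is of type $\F_{n+1}$.
\end{prop}

\begin{proof}
The edge group of $G^+$ maps onto $Q$, so $N^+$ is transitive on the vertices
and on the edges of the Bass--Serre tree. Therefore $N^+$ is the HNN extension
of $V=N\times\Theta$ with stable letter $t$ and edge group
$\Theta_0=u^{-1}(N)$. As $\Theta_0/L\cong N\times N$, the groups $\Theta_0$,
$V$ and $N^+$ are of type $\F_n$.

Let $\Theta_1=\ker v\le\Theta_0$. Then $u$ maps $\Theta_1$ onto $N$ with kernel
$L$, and
\begin{equation}\label{e:mit}
t^{-1}(u(\theta),\theta)\,t=(1,\theta)\qquad\text{for }\theta\in\Theta_1 .
\end{equation}
We exploit this relation in the spirit of the mitoses of Baumslag, Dyer and
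Heller \cite{BDH}. It shows at once that $\Theta$ and $t$ generate $N^+$, which
settles the case $n=0$.

Let $n=1$. Choose generators $a_1,\dots,a_m$ of $N$ and elements
$b_i\in\Theta_1$ with $u(b_i)=a_i$. Choose a finite generating set of
$\Theta_0$ that includes the $b_i$ and generators of $L$. Then $N^+$ is
presented, on the $a_i$, the generators of $\Theta$ and $t$, by the relations
of $N$ together with a finite set $\mathcal R$. The set $\mathcal R$ consists
of defining relations for $\Theta$, relations making the $a_i$ commute with
$\Theta$, and one HNN relation for each generator of $\Theta_0$. These last
include $t^{-1}a_ib_it=b_i$ and relations making $t$ commute with $L$. If
$w(a_1,\dots,a_m)=1$ in $N$, then $w(b)=w(b_1,\dots,b_m)$ lies in $L$, and from
$\mathcal R$ alone we deduce
$$
t^{-1}w(a)w(b)\,t=w(b)=t^{-1}w(b)\,t.
$$
So $w(a)=1$ is a consequence of $\mathcal R$, and $N^+$ is finitely presented.

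Let $n\ge2$ and let $M$ be a product module over $N^+$. We must show that
$H_n(N^+;M)=0$. Since $H_{n-1}(\Theta_0;M)=0$, the Mayer--Vietoris sequence
shows that $H_n(V;M)\to H_n(N^+;M)$ is onto. Let
$D=\{(u(\theta),\theta)\mid\theta\in\Theta_1\}\le V$. Then $D\cap\Theta=L$ and
$D/L=V/\Theta=N$, so there is a commutative square
$$
\begin{array}{ccc}
H_n(D;M)&\longrightarrow&H_n(V;M)\\
\downarrow&&\downarrow\\
H_n(N;M_L)&\longrightarrow&H_n(N;M_\Theta)
\end{array}
$$
whose vertical arrows are edge maps of Hochschild--Serre spectral sequences.
The left one is onto, because $H_j(L;M)=0$ for $0<j<n$. The right one is an
isomorphism, because $H_j(\Theta;M)=0$ for all $j>0$. The bottom arrow is onto,
because $M_L\to M_\Theta$ is a product of surjections of free $\Z N$-modules
and therefore splits. It follows that $H_n(D;M)\to H_n(N^+;M)$ is onto. But
$D\le t\Theta t^{-1}$ by \eqref{e:mit}, so this map factors through
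$H_n(t\Theta t^{-1};M)=0$.
\end{proof}

\section{The proof of Theorem \ref{t:main}}

If $Q$ is of type $\F_{n+1}$, Theorem \ref{t:rips} provides the required
sequences, with $G$ of type $\F$. In general we use the main theorem of
\cite{OAI}: \emph{there is a group $U$ that is of type $\F_m$ for all $m$ and
contains every finitely presented group.} Apply Theorem \ref{t:rips} to $U$ and
let $G$ be the preimage of $Q\le U$. It is residually finite, the kernel is
still of type $\F_n$, and $G$ is finitely presented if $n\ge2$. (The case $n=1$
is covered by Theorem \ref{t:rips} directly.)

Conditions (1) and (2) are sufficient by Lemma \ref{l:BG}. For necessity we
follow \cite{B}, feeding in the new sequences. Suppose that $\hat\iota$ is
always an isomorphism. Its surjectivity for one sequence gives $\hat Q=1$.
So $Q$ is perfect and has a universal central extension
$$
1\to H_2(Q;\Z)\to\tilde Q\to Q\to1 .
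$$
The kernel is a finitely generated abelian group, so $\tilde Q$ is finitely
presented, and of type $\F_{n+1}$ if $Q$ is. A finite quotient of $\tilde Q$ is
perfect and is the image of the centre, so it is trivial.

Choose a sequence $1\to I\to G\to\tilde Q\to1$ of the kind under consideration,
and let $N$ be the kernel of $G\to Q$. As $N/I\cong H_2(Q;\Z)$, the group $N$
is of type $\F_n$, so $\hat N\to\hat G$ is an isomorphism. Now $I$ is dense in
$\hat G$, hence in $\hat N$. Thus $H_2(Q;\Z)$ has no non-trivial finite
quotient, and it must be zero.\hfill$\square$

\section{An element whose order is constrained}

The proof of Theorem \ref{t:decide} is independent of the preceding sections.
We first build a residually finite group $A$ with an element $a$ whose order in
finite quotients is never divisible by a prime in $\Sigma$. Identifying an
element $r$ of another group with $a$ then imposes the relation $r=1$ on the
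$\ell$-parts of elements in finite quotients, for $\ell\in\Sigma$, while the
prime $11$ remains available for proving residual finiteness.

Let $(\phi_k)_{k\ge1}$ be a sequence of homomorphisms from a countable group
$G$ to finite groups. We say that it \emph{separates} a subgroup $C$ if each
$g\notin C$ satisfies $\phi_k(g)\notin\phi_k(C)$ for all large $k$, and we call
it an \emph{approximation} of $G$ if it separates the trivial subgroup. The
next lemma is a form of an argument of Baumslag \cite{baum}.

\begin{lemma}\label{l:approx}
Suppose that $G_1$ and $G_2$ have approximations that separate a common
subgroup $C$ and have, for each $k$, the same kernel on $C$. Then
$G=G_1*_CG_2$ has an approximation that has the given kernels on $G_i$ and
separates every subgroup of $G_i$ that was separated before $(i=1,2)$.
\end{lemma}

\begin{proof}
The $k$-th maps combine to send $G$ onto an amalgam
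$\bar G_1*_{\bar C}\bar G_2$ of their images. Each reduced word stays reduced
for large $k$, so an element outside $G_i$ is eventually sent outside
$\bar G_i$. Enumerate $G$ as $g_1,g_2,\dots$. The $k$-th amalgam is virtually
free, so it has a map to a finite group that is injective on
$\bar G_1\cup\bar G_2\cup\{\bar g_1,\dots,\bar g_k\}$. Compose with this map.
\end{proof}

The normal form theorem for amalgams gives:

\begin{lemma}\label{l:inj}
If a homomorphism $f:G_1*_CG_2\to G_1'*_{C'}G_2'$ restricts to injections
$f_i:G_i\to G_i'$ with $f_i^{-1}(C')=C$, then $f$ is injective and
$f^{-1}(G_i')=G_i$.
\end{lemma}

\begin{prop}\label{p:odd}
There are a group $A_0$ of type $\F$ and an element $s\in A_0$ that has odd
order in every finite quotient, such that $A_0$ has an approximation separating
$\<s\>$ in which $\phi_k(s)$ has order $m_k=5\cdot11^k$.
\end{prop}

\begin{proof}
Let $\OO$ be a maximal order in the rational quaternion algebra ramified
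exactly at $2$ and $3$. We need the following facts \cite{voight}. The group
$\OO^1$ of elements of reduced norm $1$ is a cocompact lattice in
$\SL_2(\mathbb R)$, and is dense in $\prod_p(\OO\otimes\Z_p)^1$ (strong
approximation). The ring $\OO\otimes\Z_2$ consists of all elements of
$\OO\otimes\mathbb Q_2$ with integral reduced norm, and it contains a primitive
cube root of unity $\omega$.

Identify $\OO$ with $\Z^4$ and let $B$ be the kernel of
$\SL_4(\Z[\frac12])\to\SL_4(\Z/5)$. This is a torsion-free $S$-arithmetic
group, so it is of type $\F$ \cite{BS}. Each subgroup of finite index in $B$
contains a principal congruence subgroup of odd level \cite{BMS}. Left
multiplication embeds the closed surface group
$C=\{c\in\OO^1\mid c\equiv1\bmod5\}$ in $B$. Put
$$
A_0=(\OO\rtimes C)*_CB,
$$
a group of type $\F$, and let $s$ be the element $1$ of the additive group
$\OO$.

An element of $B$ that commutes with all right multiplications is left
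multiplication by some $c\in\OO[\frac12]$ with $\nrd(c)^2=1$ and
$c\equiv1\bmod5$. Then $\nrd(c)=1$, so $c$ is integral at $2$, and $c\in C$.
Thus each element of $B\smallsetminus C$ fails to commute with some right
multiplication, and the failure persists modulo $m_k$ for large $k$. So
reduction modulo $m_k$ is an approximation of $B$ that separates $C$. The maps
$\OO\rtimes C\to(\OO/m_k\OO)\rtimes\SL_4(\Z/m_k)$ form an approximation with
the same kernels on $C$. It separates $C$, and also $\<s\>$, which is a direct
summand of $\OO$. Lemma \ref{l:approx} now gives the approximation of $A_0$.

Let $f$ map $A_0$ to a finite group. It kills a principal congruence subgroup
of $B$ of odd level $m$. Choose $c\in\OO^1$ with $c\equiv1\bmod5m$ and
$c\equiv\omega\bmod2$. Then $f(c)=1$, so $f$ kills $(c-1)\OO$. This subgroup
has index $\nrd(c-1)^2$ in $\OO$, which is odd because $\nrd(\omega-1)=3$.
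\end{proof}

\begin{prop}\label{p:A}
There are a group $A$ of type $\F$, an element $a\in A$ and injective
endomorphisms $\mu_n$ of $A$ $(n\ge1)$ such that:
\begin{enumerate}
\item $\mu_m\mu_n=\mu_{mn}$, $\mu_n(a)=a^n$ and $\mu_n^{-1}\<a\>=\<a\>$;
\item $A$ has an approximation separating $\<a\>$ in which $\phi_k(a)$ has
order $11^k$;
\item for each homomorphism $f$ from $A$ to a finite group there is an integer
$\lambda\ge1$, with no prime factor in $\Sigma$, such that $f(a)^\lambda=1$ and
$f\mu_n=f$ whenever $n\equiv1\bmod\lambda$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\eta=\left(\begin{smallmatrix}1&1\\1&0\end{smallmatrix}\right)$, let $s$
act on $\Z^2$ as $\eta^2$, and put
$$
A=(\Z^2\rtimes\<s\>)*_{\<s\>}A_0,\qquad a=(1,0)\in\Z^2.
$$
Let $\mu_n$ be multiplication by $n$ on $\Z^2$ and the identity on $A_0$.
Injectivity and (1) follow from Lemma \ref{l:inj}. As
$\eta^{10}\equiv I\bmod11$, we have $\eta^{2m_k}\equiv I\bmod11^k$. The maps
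$\Z^2\rtimes\<s\>\to(\Z/11^k)^2\rtimes\Z/m_k$ form an approximation separating
$\<s\>$ and $\<a\>$, so Lemma \ref{l:approx} gives (2).

For (3), let $j$ be the order of $f(s)$, which is odd, and let $\lambda$ be the
trace of $\eta^j$. Since $\det\eta^j=-1$, we have
$\eta^{2j}-I=\lambda\eta^j$, so $f$ kills $\lambda\Z^2$. The discriminant
$\lambda^2+4$ of $\eta^j\in\Z[\eta]$ is $5$ times a square. Hence $5$ is a
non-zero square modulo each odd prime dividing $\lambda$, and by quadratic
reciprocity no such prime lies in $\Sigma$.
\end{proof}

\section{A module that recognises a set of primes}

Counter machines were used to control finite quotients of groups by Slobodskoi
\cite{slob}. We need a linear variant in which the input of the machine is the
characteristic.

\begin{prop}\label{p:module}
Let $S$ be a recursively enumerable set of primes. There are a residually
finite group $E$ of type $\F$ and a finitely generated left ideal
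$J\subset\Z E$ such that, for each odd prime $\ell$, the module $W=\Z E/J$ has
a non-zero finite quotient of exponent $\ell$ if and only if $\ell\in S$.
\end{prop}

\begin{proof}
A counter machine has counters $1,\dots,d$, holding non-negative integers, and
states $1,\dots,h$. It halts in state $h$. Each other state $j$ carries one
instruction, of one of two kinds:
\begin{itemize}
\item[(a)] add $1$ to counter $i$ and go to state $j'$;
\item[(b)] if counter $i$ is positive, subtract $1$ from it and go to state
$j'$, and otherwise go to state $j''$.
\end{itemize}
There is a machine that, started in the configuration $c_n=(1;n,0,\dots,0)$,
halts if and only if $n\in S$ \cite{minsky}. By making it work on a copy of its
input, we may assume that the first counter holds $n$ when it halts. We add an
index $0$, which will record time.

Let $E$ be the free product of $\prod_{i=0}^d\mathrm{Free}(\alpha_i,\beta_i)$
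with the free group on the letters $\gamma_w,\gamma_w'$ that appear below. In
$\Z E$ put $\tau_i=1-\alpha_i$ and $\e_i=\beta_i-1$. Those with different
subscripts commute. Put $\e=\e_2\cdots\e_d$. The left module $W$ has generators
$w_1,\dots,w_h,p,q$. For each state $j<h$, according to its instruction, we
impose
\begin{equation}\label{e:M}
\text{(a)}\ \ w_j=\tau_0\tau_iw_{j'};\qquad
\text{(b)}\ \ \tau_iw_j=\tau_0w_{j'},\quad\e_iw_j=\tau_0\e_iw_{j''}.
\end{equation}
We also impose
\begin{gather}
\tau_0\e w_1=0,\label{e:T}\\
\e_0p=\e_0\e w_1,\quad\tau_0p=\tau_1p,\quad
\tau_0q=\tau_1(q+p),\quad\e_0q=\e_1q=0.\label{e:C}
\end{gather}
Finally, with $z=\e_0\e_1\alpha_1^{-1}\e w_1$, we impose for each generator $w$
the relation
\begin{equation}\label{e:Z}
w=(\gamma_w-\gamma_w')z.
\end{equation}
So $W$ is finitely presented and generated by $z$, and it has the form
$\Z E/J$ with $J$ finitely generated.

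Suppose that $\ell\notin S$, and calculate in a finite quotient $V$ of $W$ with
$\ell V=0$. For a configuration $c=(j;n_1,\dots,n_d)$ and $t\ge0$, put
$$
[t,c]=(\e_0\tau_0^t)(\e_1\tau_1^{n_1})\cdots(\e_d\tau_d^{n_d})\,w_j,
\qquad z_n=[0,c_n].
$$
By \eqref{e:M}, $[t,c]=[t+1,c']$ if $c'$ is the successor of $c$. By
\eqref{e:T}, $[t,c_n]=0$ for $t>0$. As $V$ is finite, $\tau_0^k=\tau_0^{2k}$ on
$V$ for some $k\ge1$. If $n\notin S$, let $c$ be the configuration reached from
$c_n$ after $k$ steps; then
$$
z_n=[k,c]=[2k,c]=[k,c_n]=0.
$$
Next, \eqref{e:C} and induction give $\tau_0^nq=\tau_1^n(q+np)$. Applying
$\e_0\e_1$ we get $nz_n=0$. Each $n\in S$ is prime to $\ell$, so $z_n=0$ for
these $n$ too. On $V$ the operator $\alpha_1^{-1}$ is a polynomial in $\tau_1$,
so $z$ is a linear combination of the $z_n$. Hence $z=0$ and $V=0$.

Now suppose that $\ell\in S$, and that the machine takes $c_\ell$ to the
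halting configuration $c_*$ in $T$ steps. Consider functions from $\N^{d+1}$ to
$\Z/\ell$, in the variables $n_0=t,n_1,\dots,n_d$. Let $\tau_i$ act by
substituting $n_i+1$ for $n_i$, and let $\e_i$ act as multiplication by the
indicator function of $\{n_i=0\}$. Let $w_j$ be the indicator function of the
set of points such that $t\le T$ and $(j;n_1,\dots,n_d)$ reaches $c_*$ in
exactly $T-t$ steps. Let $p$ be the indicator function of
$\{t+n_1=\ell,\ n_2=\dots=n_d=0\}$, and let $q=tp$.

These functions have finite support, so they lie in the finite space $V$ of
functions supported on a large cube $\{0,\dots,R\}^{d+1}$. On $V$ each $\tau_i$
is nilpotent and each $\e_i$ is idempotent. As $\ell$ is odd, $\alpha_i$ and
$\beta_i$ are invertible, and those with different subscripts commute. The
relations \eqref{e:M} hold by the definition of $w_j$. Since the machine
preserves its input, $\e w_1$ is the indicator function of the single point
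$(0,\ell,0,\dots,0)$. The relations \eqref{e:T} and \eqref{e:C} follow, the
equality $\e_1q=0$ holding because $\ell=0$ in $\Z/\ell$. As
$\alpha_1^{-1}=\sum_n\tau_1^n$, the element $z$ is the indicator function of
the origin, so $z\ne0$. Every element of $V$ is a difference of two non-zero
vectors, so we can choose $\gamma_w,\gamma_w'\in\mathrm{GL}(V)$ satisfying
\eqref{e:Z}. The image of $W$ in $V$ is the required quotient.
\end{proof}

\section{The proof of Theorem \ref{t:decide}}

Take $E$, $J$ and $W$ from Proposition \ref{p:module}. Let $\Delta$ be the
diagonal of $E\times E$ and put
$$
H=\<\,E\times E,\ \sigma,\ \kappa\mid\sigma\text{ and }\kappa
\text{ commute with }\Delta\,\>.
$$
Since $H=((E\times1)*\mathrm{Free}(\sigma,\kappa))\rtimes\Delta$, it is
residually finite and of type $\F$. Regard $J$ as a subset of $\Z[E\times1]$
and consider the following elements of $\Z H$:
\begin{equation}\label{e:rel}
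(1,g)-1,\quad(g,1)\sigma-\sigma,\quad\kappa-1,\quad
\kappa\sigma-\sigma-1,\quad\rho+\kappa-1.
\end{equation}
Here $g$ runs over a finite set of non-trivial generators of $E$, and $\rho$
over a finite set of generators of $J$. Each of these elements has a
coefficient equal to $1$. Let $\Omega\subset H$ be the union of their supports.

Let $\LL$ be the graph with vertices $x_h,y_h$ $(h\in H)$, on which $H$ acts by
left translation of subscripts, in which distinct vertices are adjacent if they
lie in a common translate of $\{x_\omega\mid\omega\in\Omega\}\cup\{y_1\}$. It
is locally finite. Let $K$ be the right-angled Artin group on $\LL$, and put
$G_0=K\rtimes H$, $x=x_1$ and $y=y_1$. The $x_\omega$ $(\omega\in\Omega)$ and
$y$ form a basis of a free abelian subgroup $Z\le K$. Each element
$\sum n_\omega\omega$ of \eqref{e:rel} determines a primitive element
$\prod x_\omega^{n_\omega}$ of $Z$. Call these $r_1,\dots,r_{m-1}$, and put
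$r_m=y$.

\begin{lemma}\label{l:G0}
$G_0$ is of type $\F$. It has an approximation such that, for every primitive
$r\in Z$, the subgroup $\<r\>$ is separated and $\phi_k(r)$ has order $11^k$.
\end{lemma}

\begin{proof}
$G_0$ acts on the universal cover of the Salvetti complex of $K$, which is
contractible, with finitely many orbits of cubes. The vertex stabilisers are
conjugate to $H$. The other cubes have trivial stabilisers, because $H$ is
torsion-free and acts freely on the vertices of $\LL$. So $G_0$ is of type $\F$
\cite[\S7.3]{geo}.

Let $H_1\ge H_2\ge\cdots$ be normal subgroups of finite index in $H$ with
trivial intersection. We may assume that no element of $H_1$ moves a vertex of
$\LL$ to an adjacent vertex. Let $K_j$ be the right-angled Artin group on the
finite graph $H_j\backslash\LL$, and let $K_{j,k}$ be its largest quotient of
nilpotency class at most $k$ and exponent dividing $11^k$. This is a finite
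group. Define $\phi_k$ to be the product of the maps
$G_0\to K_{j,k}\rtimes H/H_j$ for $j\le k$.

The image of $\<r\>$ in $K_j$ is an infinite cyclic retract: retract first onto
the copy of $Z$, and then onto its direct summand $\<r\>$. So $\phi_k(r)$ has
order $11^k$. Let $g\notin\<r\>$. If $g\notin K$, it is separated from $\<r\>$
in some $H/H_j$. Suppose that $g\in K$. Any finite full subgraph of $\LL$ maps
isomorphically onto a full subgraph of $H_j\backslash\LL$ for large $j$, so for
some $j$ the image of $g$ in $K_j$ is moved by the retraction onto $\<r\>$.
This retraction descends to $K_{j,k}$. Right-angled Artin groups are residually
finite $11$-groups, so it still moves the image of $g$ when $k$ is large.
Thus $\<r\>$ is separated. The same argument, with the trivial retraction,
applies to the trivial subgroup.
\end{proof}

\noindent\textbf{The groups $P_n$.}
Take copies $(A_i,a_i)$ of the pair $(A,a)$ of Proposition \ref{p:A}, for
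$1\le i\le m$. Form $G$ by amalgamating each $A_i$ with $G_0$ along $a_i=r_i$,
and put
$$
P_n=G*_{\,yx^n=a}A .
$$
Since $yx^n$ is primitive in $Z$, repeated use of Lemma \ref{l:approx} shows
that $P_n$ is residually finite. Let $X$ be the wedge of finite classifying
spaces for $G$ and $A$, and let $b=a^{-1}y$. Then $X_n$ is homotopy equivalent
to the graph of aspherical spaces associated to this amalgam, so it is a
classifying space for $P_n$. This proves (1).

Define $u_n:P_n\to P_1$ to be the identity on $H$, on the $x_h$ and on
$A_1,\dots,A_{m-1}$, to send $y_h$ to $y_h^n$, and to be $\mu_n$ on $A_m$ and
$A$. This respects the amalgamations, since $yx^n\mapsto(yx)^n$. Each member of
a fixed finite generating set is either fixed or raised to its $n$-th power, so
the sequence $(u_n)$ is recursive.

By the normal form theorem for right-angled Artin groups, $u_n$ is injective on
$K$, hence on $G_0$. It commutes with the standard retraction $K\to Z$, so the
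preimage of $Z$ in $G_0$ is $Z$. By primitivity, the preimages in $G_0$ of
$\<r_i\>$ and $\<yx\>$ are $\<r_i\>$ and $\<yx^n\>$. Repeated use of Lemma
\ref{l:inj} shows that $u_n$ is injective and that $u_n^{-1}(G_0)=G_0$. In
particular $y$ is not in the image if $n>1$. This proves (2).

\begin{lemma}\label{l:key}
Let $\ell\in\Sigma$. If $\ell\notin S$, then $x$ has order prime to $\ell$ in
every finite quotient of $G$. If $\ell\in S$, then $x$ has order $\ell$ in some
finite quotient of $P_\ell$.
\end{lemma}

\begin{proof}
Let $f$ map $G$ to a finite group $\Phi$. Choose an integer $e$ such that the
$e$-th power of each element of $\Phi$ is its $\ell$-part. There is a
homomorphism $\psi:G_0\to\Phi$ that agrees with $f$ on $H$ and sends each
vertex $v$ of $\LL$ to $f(v)^e$. For $r\in Z$ we have $\psi(r)=f(r)^e$, so
$\psi(r_i)=1$ for all $i$, by Proposition \ref{p:A}(3).

Let $H$ act on $\Phi$ by conjugation, and consider the commuting elements
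$\xi=\psi(x)$ and $\xi'=\psi(x_\sigma)$. The first four entries of
\eqref{e:rel} say that $1\times E$ fixes $\xi$, that $E\times1$ fixes $\xi'$,
that $\kappa\cdot\xi=\xi$ and that $\kappa\cdot\xi'=\xi\xi'$. For $g\in E$
write $\xi_g=(g,g)\cdot\xi$ and $\xi'_g=(g,g)\cdot\xi'$. Applying $(g,g')$ to
the relation $[\xi,\xi']=1$, and then applying $\kappa$, we obtain
$$
[\xi_g,\xi'_{g'}]=1\qquad\text{and}\qquad[\xi_g,\xi_{g'}\xi'_{g'}]=1.
$$
So the $\xi_g$ commute with one another. They generate a finite abelian
$\ell$-group $Y$, which is a module over $E\times1$ generated by $\xi$. By the
last entry of \eqref{e:rel}, $Y$ is a quotient of $W$. If $\ell\notin S$ then
$Y/\ell Y=0$, so $\xi=1$, which is the first assertion.

If $\ell\in S$, let $V$ be a non-zero finite quotient of $W$ of exponent
$\ell$, and let $z\in V$ be the image of $1\in\Z E$. Make $H$ act on
$V\oplus V$, with $E\times E$ acting factorwise, $\sigma(v,v')=(v',v)$ and
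$\kappa(v,v')=(v+v',v')$. Map $G_0$ to
$(V\oplus V)\rtimes\mathrm{GL}(V\oplus V)$ by $x_h\mapsto h(z,0)$ and
$y_h\mapsto0$. This kills $yx^\ell$ and every $r_i$, so it extends to a
homomorphism on $P_\ell$ that is trivial on all the copies of $A$. The image of
$x$ has order $\ell$.
\end{proof}

\noindent\textbf{The profinite completions.}
Fix $\ell\in\Sigma$. Let $f$ map $P_1$ to a finite group. By Proposition
\ref{p:A}(3) there is $\ell'\ge1$ with $f\mu_\ell\mu_{\ell'}=f$ on $A_m$ and on
$A$. As $y\in A_m$, it follows that $fu_\ell$ and $f$ have the same image. So
$\hat u_\ell$ is onto. Moreover $f(y)$ and $f(yx)$ commute and have orders
prime to $\ell$, so $f(x)$ has order prime to $\ell$. By Lemma \ref{l:key},
$\hat u_\ell$ is therefore not an isomorphism if $\ell\in S$.

Suppose that $\ell\notin S$, and now let $f$ map $P_\ell$ to a finite group.
By Lemma \ref{l:key} we can choose $\ell'\ge1$ with $\ell\ell'\equiv1$ modulo
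the order of $f(x)$ and modulo the integers $\lambda$ that Proposition
\ref{p:A}(3) associates to $f|_{A_m}$ and $f|_A$. Define $f'$ on $P_1$ to agree
with $f$ on $H$, on the $x_h$ and on $A_1,\dots,A_{m-1}$, to send $y_h$ to
$f(y_h)^{\ell'}$, and to be $f\mu_{\ell'}$ on $A_m$ and $A$. It is well
defined, because $f'(a_m)=f(y)^{\ell'}=f'(y)$ and
$$
f'(a)=f(yx^\ell)^{\ell'}=f(y)^{\ell'}f(x)=f'(yx).
$$
By the choice of $\ell'$ we have $f'u_\ell=f$. Thus every homomorphism from
$P_\ell$ to a finite group extends to $P_1$, and $\hat u_\ell$ is injective.

Finally, finitely generated profinite groups are Hopfian, so the surjection
$\hat u_\ell$ is an isomorphism if and only if $\hat P_\ell\cong\hat P_1$.
This proves (3), and with it Theorem \ref{t:decide}.\hfill$\square$

\medskip

\noindent\textbf{The proof of Corollary \ref{c:decide}.}
The set $\Sigma$ is infinite and recursive, so it has recursively enumerable
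subsets $S$ that are not recursive. For such $S$ the first assertion is
immediate from (3). Suppose that the groups $P_\ell$ with
$\ell\in\Sigma\smallsetminus S$ fell into finitely many isomorphism classes. By
(3), no $P_\ell$ with $\ell\in S$ lies in one of these classes. We could then
enumerate $\Sigma\smallsetminus S$ by searching for isomorphisms from the
$P_\ell$ to finitely many fixed finitely presented groups, and $S$ would be
recursive.\hfill$\square$

\begin{remark}
In Theorem \ref{t:decide}, as in \cite{B}, it is injectivity of $\hat u_\ell$
that cannot be decided, whereas in \cite{BW2} it is surjectivity. Surjectivity
is also undecidable in a fixed group of type $\F$. Let $\nu_n$ be the
endomorphism of $G$ that fixes $H$, raises every vertex of $\LL$ to its $n$-th
power, and is $\mu_n$ on each $A_i$. It is injective for the same reason that
$u_n$ is. If $\ell\in\Sigma\smallsetminus S$, then each map $f$ from $G$ to a
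finite group satisfies $f\nu_\ell\nu_{\ell'}=f$ for some $\ell'$, so
$\hat\nu_\ell$ is onto, hence an automorphism. If $\ell\in S$, the map
constructed in Lemma \ref{l:key} sends $\nu_\ell(G)$, but not $x$, into
$\mathrm{GL}(V\oplus V)$, so $\hat\nu_\ell$ is not onto.
\end{remark}

\end{document}
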